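\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\title[Length multiplicities]{Multiplicities in the length spectrum of hyperbolic surfaces and three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


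\begin{document}

\begin{abstract}
We show that an orientable hyperbolic surface of finite area has at most $e^{(2/3+o(1))L}$ closed geodesics of length exactly $L$. The prime geodesic theorem gives the exponent $3/4$, and arithmetic surfaces show that the exponent cannot be less than $1/2$. More generally, we obtain the exponent $2\delta/3$ for every non-elementary geometrically finite Kleinian group of critical exponent $\delta$. The proof deforms the group to one with algebraic entries, cuts each geodesic into two arcs, and counts pairs of geodesics with a common arc by means of the divisor bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an orientable hyperbolic surface of finite area, and let $m(L)$ be the number of closed geodesics on $M$ of length exactly $L$. We prove that
\begin{equation}\label{eq:intro}
	m(L)\ll_{M,\epsilon} e^{(\frac23+\epsilon)L}.
\end{equation}
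The surface is not assumed to be arithmetic or generic. The estimate is a special case of Theorem~\ref{thm:main}, which covers geometrically finite hyperbolic orbifolds of dimension two and three and gives the exponent $2\delta/3$, where $\delta$ is the critical exponent.

The multiplicities $m(L)$ are unbounded on every surface. This was observed by Randol~\cite{RandolMult} as a consequence of trace identities of Horowitz~\cite{Horowitz}; see Masters~\cite{Masters} for three-manifolds. On an arithmetic surface they are exponentially large. Indeed, there are then only $O(e^{L/2})$ distinct lengths up to $L$ (see \cite{LuoSarnak}), so $m(L)\gg e^{L/2}/L$ along a sequence of lengths. Exponential growth is not confined to the arithmetic case, and Bogomolny and Schmit~\cite{BS} have studied it for non-arithmetic Hecke triangle groups. This raises the question of how large $m(L)$ can be on an arbitrary surface.

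As far as we know, the best general answer until now came from the prime geodesic theorem, since a jump of the counting function is bounded by its error term. The Selberg trace formula gives in this way
\begin{equation}\label{eq:threequarters}
	m(L)\ll e^{3L/4},
\end{equation}
up to a power of $L$; see \cite{RandolPGT} and \cite[Theorem~10.5]{Iwaniec}. For three-manifolds of finite volume, Sarnak's prime geodesic theorem~\cite{Sarnak} gives the exponent $5/3$, which we replace by $4/3$. For surfaces of infinite area, Naud's error term~\cite{Naud} gives an exponent less than $\delta$, but the saving is not explicit when $\delta\le\frac12$.

Our argument does not use spectral theory. We write a group element of trace $t$ as a product $gh$ of a short element and a long one, and we study the equation $\tr(gh)=t$ from both sides. If it has many solutions, then many $h$ can be completed by two different elements $g$ and $g'$. If instead $g$ and $g'$ are fixed, then $h$ is confined to a conic, and we show that such a conic contains very few elements of the group. The last step is arithmetic. It applies to every surface because the group can be deformed to one with algebraic entries without destroying any coincidence between lengths.

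Several ingredients are taken from earlier work. The double count is that of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST}. For the modular group, pairs of nearby geodesics of equal length are counted by a divisor bound in Linnik's basic lemma; see \cite{ELMV}. There one sums over the trace of the quotient of the two elements, which is a small integer, whereas we must sum over the quotient itself. Replacing a ball in a group or semigroup by a product set is a basic device in the work of Bourgain and Kontorovich, for instance in~\cite{BK}. Finally, Chang~\cite{Chang} counted solutions of multiplicative equations in complex numbers by passing to algebraic numbers and applying the divisor bound.

We do not reach the exponent $1/2$, so the largest exponent that occurs among surfaces of finite area is only located in the interval $[\frac12,\frac23]$. The proof also depends on exact equality of lengths, and it does not improve the error term in the prime geodesic theorem.

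\section{Statement of Results}\label{sec:results}

Throughout, $\Gamma$ is a discrete, non-elementary, geometrically finite subgroup of $\SL_2(\CC)$ containing $-1$. It may have torsion and parabolic elements. This class includes the lattices of $\SL_2(\CC)$ and all non-elementary finitely generated Fuchsian groups. Implied constants may depend on $\Gamma$.

An element $\gamma\in\SL_2(\CC)$ is loxodromic if $\tr\gamma\notin[-2,2]$. It then has an eigenvalue $\lambda$ with $|\lambda|>1$, and it translates its axis in $\HH^3$ through the distance
\[
	\ell(\gamma)=2\log|\lambda|.
\]
Let $m_\Gamma(L)$ be the number of conjugacy classes of loxodromic $\gamma\in\Gamma$ with $\ell(\gamma)=L$. This is an upper bound for the number of closed geodesics of length $L$, primitive or not, on $\Gamma\backslash\HH^3$, and on $\Gamma\backslash\HH^2$ if $\Gamma$ is Fuchsian.

For a base point $o\in\HH^3$, to be chosen in Section~\ref{sec:cut}, write
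\[
	|\gamma|=\dist(o,\gamma o),\qquad \cB(R)=\{\gamma\in\Gamma:|\gamma|\le R\}.
\]
The critical exponent $\delta$ is the abscissa of convergence of $\sum_{\gamma}e^{-s|\gamma|}$. It equals $1$ for lattices in $\SL_2(\R)$ and $2$ for lattices in $\SL_2(\CC)$. By a theorem of Sullivan~\cite{Sullivan},
\begin{equation}\label{eq:ball}
	\#\cB(R)\ll e^{\delta R}\qquad(R\ge0).
\end{equation}

We measure algebraic numbers as follows. A finite set of algebraic numbers has \emph{size at most $B$} if there is a positive integer $q\le B$ such that, for every $\alpha$ in the set, $q\alpha$ is an algebraic integer whose conjugates all have absolute value at most $B$. The size of a set of matrices is the size of the set of their entries. We always take $B\ge16$, and we put
\[
	\Delta(B)=\exp\left(\frac{\log B}{\log\log B}\right).
\]
Note that $\Delta(B^k)\le\Delta(B)^k$ for $k\ge1$. A set of size at most $B$ still has size at most $B^{O(1)}$ after we adjoin all values taken on it by a fixed polynomial with integer coefficients. The same holds if we adjoin the roots $\lambda$ of $X^2-\alpha X+1$ for all $\alpha$ in the set, because $q\lambda$ is a root of $X^2-q\alpha X+q^2$.

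\begin{theorem}\label{thm:main}
Let $\Gamma$ be as above, with critical exponent $\delta$. There is a constant $C=C(\Gamma)$ such that for all $L\ge3$ we have
\[
	m_\Gamma(L)\le\exp\left(\frac{2\delta}{3}L+\frac{CL}{\log L}\right).
\]
In particular, $m_\Gamma(L)\ll_\epsilon e^{(2/3+\epsilon)L}$ for every lattice in $\SL_2(\R)$, and $m_\Gamma(L)\ll_\epsilon e^{(4/3+\epsilon)L}$ for every lattice in $\SL_2(\CC)$.
\end{theorem}

We deduce the theorem at once from the results of Sections~\ref{sec:cut}--\ref{sec:count}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rep}, each class counted by $m_\Gamma(L)$ has a representative in $\cB(R)$, where $R=L+O(1)$. Let $\cS$ be a set of such representatives. Proposition~\ref{prop:cut} provides sets $\cP,\cQ\subset\cB(O(R))$ with
\[
	\cS\subset\cP\cQ,\qquad \#\cP\ll R^2e^{\delta R/3},\qquad \#\cQ\ll R^2e^{2\delta R/3}.
\]
Let $\sigma:\Gamma\to\SL_2(K)$ be the injective homomorphism of Proposition~\ref{prop:deform}. Its image is discrete, the elements of $\sigma(\cS)$ are loxodromic and have a common length, and $\sigma(\cS\cup\cP\cup\cQ)$ has size at most $B=e^{O(R)}$. By Proposition~\ref{prop:traces}, the elements of $\sigma(\cS)$ have at most $\Delta(B)^{O(1)}$ different traces. Applying Proposition~\ref{prop:bilinear} to $\sigma(\cP)$, $\sigma(\cQ)$ and each of these traces, we obtain
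\[
	m_\Gamma(L)=\#\cS\le\Delta(B)^{O(1)}\left(\#\cQ+\#\cP\,(\#\cQ)^{1/2}\right)\ll R^3e^{2\delta R/3}e^{O(R/\log R)}.\qedhere
\]
\end{proof}

\section{Cutting geodesic segments}\label{sec:cut}

In this section we cover the ball $\cB(R)$ efficiently by a product of two sets. Some care is needed because the point at which we wish to cut a geodesic may lie deep in a cusp.

Let $\cC\subset\HH^3$ be the convex hull of the limit set of $\Gamma$. We use the following standard consequences of geometric finiteness; see \cite{Bowditch}. The group $\Gamma$ is finitely generated. There is a $\Gamma$-invariant family of pairwise disjoint open horoballs, one at each parabolic fixed point, such that $\Gamma$ acts cocompactly on their complement $\cC_0$ in $\cC$. The horoballs fall into finitely many orbits, with representatives $H_1,\dots,H_r$, where possibly $r=0$. The unipotent elements of $\Gamma$ preserving $H_j$ form a group $U_j\simeq\Z^{k_j}$ with $k_j\in\{1,2\}$, and $U_j$ acts cocompactly on $\cC\cap\partial H_j$.

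Fix $o\in\cC_0$. Choose $c>0$ so that every point of $\cC_0$ is within distance $c$ of $\Gamma o$ and every point of $\cC\cap\partial H_j$ is within distance $c$ of $U_jo$. If a geodesic segment in $\cC$ enters one of the horoballs at $y$ and leaves it at $y'$, it follows that there are $j$, $g\in\Gamma$ and $u\in U_j$ with
\begin{equation}\label{eq:crossing}
	\dist(y,go)\le c\quad\text{ and }\quad\dist(y',guo)\le c.
\end{equation}

The elements of $U_j$ can be written as
\begin{equation}\label{eq:unipotent}
	u_j(n)=1+\sum_{i=1}^{k_j}n_iN_{ji},\qquad n\in\Z^{k_j},
\end{equation}
where the nilpotent matrices $N_{ji}$ are linearly independent over $\R$, and $u_j(n+n')=u_j(n)u_j(n')$. Any matrix norm satisfies $\|\gamma\|^2\asymp e^{|\gamma|}$, so
\begin{equation}\label{eq:nsize}
	1+\|n\|\asymp e^{|u_j(n)|/2}.
\end{equation}
Comparing this with \eqref{eq:ball}, we see that
\begin{equation}\label{eq:rank}
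	k_j\le2\delta.
\end{equation}

\begin{lemma}\label{lem:rep}
Every loxodromic $\gamma\in\Gamma$ is conjugate in $\Gamma$ to an element of $\cB(\ell(\gamma)+2c)$.
\end{lemma}

\begin{proof}
The axis of $\gamma$ lies in $\cC$. It is connected and is not contained in a single horoball, so it meets $\cC_0$. After conjugation it passes within distance $c$ of $o$, and then $|\gamma|\le\ell(\gamma)+2c$.
\end{proof}

\begin{proposition}\label{prop:cut}
For every $R\ge1$ there are sets $\cP,\cQ\subset\cB(O(R))$ such that
\[
	\cB(R)\subset\cP\cQ,\qquad \#\cP\ll R^2e^{\delta R/3},\qquad \#\cQ\ll R^2e^{2\delta R/3}.
\]
\end{proposition}

\begin{proof}
We start by placing $\cB(R/3+c)$ in $\cP$ and $\cB(2R/3+c)$ in $\cQ$, which is allowed by \eqref{eq:ball}. Let $\gamma\in\cB(R)$. If $|\gamma|\le R/3$, then $\gamma=\gamma\cdot1\in\cP\cQ$. Otherwise let $p$ be the point of the segment $[o,\gamma o]$ at distance $R/3$ from $o$. If $p\in\cC_0$, choose $g\in\Gamma$ with $\dist(p,go)\le c$. Then $\gamma=g\cdot g^{-1}\gamma$ again lies in $\cP\cQ$.

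In the remaining case $p$ lies in a horoball, which the segment enters at a point $y$ and leaves at a point $y'$. Put
\[
	a=\lfloor\dist(o,y)\rfloor\le R/3,\qquad b=\lfloor\dist(y',\gamma o)\rfloor\le2R/3,
\]
so that $\dist(y,y')\le R-a-b$. By \eqref{eq:crossing} and \eqref{eq:nsize} we have $\gamma=g\,u_j(n)\,h$ with
\[
	g\in\cB(a+c+1),\qquad h\in\cB(b+c+1),\qquad \|n\|\ll e^{(R-a-b)/2}.
\]
Let $T=\lceil e^{(2R/3-b)/2}\rceil$ and write $n=Tn'+n''$, where the coordinates of $n''$ lie in $[0,T)$. Then $\|n'\|\ll e^{(R/3-a)/2}$, and
\[
	\gamma=\bigl(g\,u_j(Tn')\bigr)\cdot\bigl(u_j(n'')\,h\bigr).
\]
Both factors lie in $\cB(O(R))$ by \eqref{eq:nsize}. We place the first in $\cP$ and the second in $\cQ$.

For fixed $(j,a,b)$, the bounds \eqref{eq:ball} and \eqref{eq:rank} show that the numbers of possibilities for the two factors are respectively
\[
	\ll e^{\delta a}e^{k_j(R/3-a)/2}\le e^{\delta R/3}
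	\quad\text{ and }\quad
	\ll e^{k_j(2R/3-b)/2}e^{\delta b}\le e^{2\delta R/3}.
\]
There are $O(R^2)$ triples $(j,a,b)$, and the proposition follows.
\end{proof}

\section{Deformation to a group with algebraic entries}\label{sec:deform}

We next move $\Gamma$ into $\SL_2$ of a number field. It is important that a single deformation preserves all coincidences between lengths, so that the field does not depend on $L$.

\begin{proposition}\label{prop:deform}
There are a number field $K\subset\CC$, stable under complex conjugation, and an injective homomorphism $\sigma:\Gamma\to\SL_2(K)$ with the following properties.
\begin{enumerate}
	\item The group $\sigma(\Gamma)$ is discrete in $\SL_2(\CC)$, and $\sigma$ takes loxodromic elements to loxodromic elements.
	\item If $\gamma,\gamma'\in\Gamma$ are loxodromic and $\ell(\gamma)=\ell(\gamma')$, then $\ell(\sigma(\gamma))=\ell(\sigma(\gamma'))$.
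	\item For $R\ge1$, the set $\sigma(\cB(R))$ has size at most $e^{O(R)}$.
\end{enumerate}
\end{proposition}

The proof uses two known results. The first is that a lattice in $\SL_2(\CC)$ is conjugate to a subgroup of $\SL_2$ of a number field \cite[Theorem~3.1.2 and Corollary~3.2.4]{MR}. The second is Marden's stability theorem \cite[Proposition~9.1]{Marden}, which reads as follows.

\begin{lemma}[Marden]\label{lem:marden}
Let $G\subset\PSL_2(\CC)$ be a torsion-free, non-elementary, geometrically finite discrete group with non-empty domain of discontinuity. Suppose that a homomorphism $G\to\PSL_2(\CC)$ takes parabolic elements to parabolic elements and is sufficiently close to the inclusion on a fixed finite generating set. Then it is given by conjugation with a quasiconformal homeomorphism of the Riemann sphere.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
If $\Gamma$ is a lattice in $\SL_2(\CC)$, we take $\sigma$ to be a conjugation, and (1) and (2) are clear. Suppose that it is not. Being geometrically finite, $\Gamma$ then has a non-empty domain of discontinuity.

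Let $\xi=(\xi_1,\dots,\xi_s)\in\R^s$ list the real and imaginary parts of the entries of a finite generating set of $\Gamma$. Put $A=\Q[\xi_1,\dots,\xi_s]$, so that $\Gamma\subset\SL_2(A[i])$. Let $V$ be the variety defined by all rational polynomials which vanish at $\xi$. As $\xi$ is a generic point of $V$ over $\Q$, it is non-singular, and $V(\R)$ is a real analytic manifold near $\xi$. Each $x\in V(\R)$ defines a ring homomorphism $A\to\R$ sending $\xi$ to $x$. It extends to $A[i]=A\oplus Ai$ and induces a homomorphism
\[
	\sigma_x:\Gamma\to\SL_2(\CC),
\]
with $\sigma_\xi$ the inclusion.

Every parabolic element of $\Gamma$ is conjugate in $\Gamma$ to some $\pm u_j(n)$ with $n\ne0$. The map $\sigma_x$ preserves the traces $\pm2$, and for $x$ near $\xi$ the images of the matrices $N_{ji}$ in \eqref{eq:unipotent} remain linearly independent over $\R$ for each $j$. Hence $\sigma_x$ takes parabolic elements to parabolic elements. By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index, and $\Gamma_0$ embeds in $\PSL_2(\CC)$. Choose a connected open neighborhood $\cU$ of $\xi$ in $V(\R)$, which is an analytic manifold and is so small that Lemma~\ref{lem:marden} applies to $\sigma_x|_{\Gamma_0}$ for all $x\in\cU$.

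Let $x\in\cU$. Conjugation by a homeomorphism of the sphere is injective and preserves both discreteness and the property of being loxodromic. Since $\Gamma_0$ has finite index, $\sigma_x$ satisfies~(1). If $\sigma_x(\gamma)=1$, then $\gamma$ has finite order, so $\tr\gamma$ is algebraic. Our ring homomorphism is injective on the field $\Q[\tr\gamma]$, so $\tr\gamma=2$ and $\gamma=1$. Thus $\sigma_x$ is injective.

To prove (2) for $\sigma_x$, let $\gamma\in\Gamma$ be loxodromic and let $\lambda_\gamma(x)$ be the eigenvalue of $\sigma_x(\gamma)$ outside the unit circle. The functions $\lambda_\gamma$ and $\overline{\lambda_\gamma}$ are real analytic on $\cU$ and integral over $A$, where we regard elements of $A$ as polynomial functions on $\cU$. For two loxodromic elements $\gamma$ and $\gamma'$, the same is therefore true of
\[
	f(x)=|\lambda_\gamma(x)|^2-|\lambda_{\gamma'}(x)|^2=e^{\ell(\sigma_x(\gamma))}-e^{\ell(\sigma_x(\gamma'))}.
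\]
Write a monic equation for $f$ in the form $f^kP(f)=0$, where $P\in A[X]$ has constant term $a_0\neq0$. If $\ell(\gamma)=\ell(\gamma')$, then $f(\xi)=0$, so the value of $P(f)$ at $\xi$ is the non-zero number $a_0$. It follows that $f$ vanishes near $\xi$, and hence on all of $\cU$.

Points with algebraic coordinates are dense in $V(\R)$. This follows from the Tarski--Seidenberg transfer principle \cite[Chapter~5]{BCR}, applied to the field of real algebraic numbers and to the intersection of $V$ with a box having rational vertices. We choose such a point $x\in\cU$ and set $\sigma=\sigma_x$ and $K=\Q(x_1,\dots,x_s,i)$.

It remains to prove (3). In both cases $\sigma$ is the restriction of an additive map on matrices, so
\begin{equation}\label{eq:sigmau}
	\sigma(u_j(n))=1+\sum_in_iN'_{ji}
\end{equation}
with fixed matrices $N'_{ji}$ over $K$. Let $\gamma\in\cB(R)$. We mark points $p_0=o,p_1,\dots,p_m=\gamma o$ along the segment $[o,\gamma o]$, taking $p_{v+1}$ to be the first point of $\cC_0$ at distance at least $1$ beyond $p_v$, or $\gamma o$ if there is none. Then $m\le R+1$. Choose $g_v\in\Gamma$ with $\dist(p_v,g_vo)\le c$, where $g_0=1$ and $g_m=\gamma$.

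If $\dist(p_v,p_{v+1})\le1$, then $g_v^{-1}g_{v+1}\in\cB(2c+1)$. Otherwise the segment enters a horoball within distance $1$ of $p_v$ and leaves it at $p_{v+1}$. In that case \eqref{eq:crossing} and \eqref{eq:nsize} give
\[
	g_v^{-1}g_{v+1}=h\,u_j(n)\,h',\qquad h,h'\in\cB(2c+1),\qquad \|n\|\ll e^{\dist(p_v,p_{v+1})/2}.
\]
Let $q_0$ be a common denominator for the entries of the finitely many matrices in $\sigma(\cB(2c+1))$ and of the $N'_{ji}$. Multiplying the factors $g_v^{-1}g_{v+1}$ together and using \eqref{eq:sigmau}, we find that $q_0^{3\lfloor R+1\rfloor}\sigma(\gamma)$ has integral entries. Under each embedding of $K$ into $\CC$ its norm is at most
\[
	e^{O(R)}\prod_{v<m}e^{\dist(p_v,p_{v+1})/2}=e^{O(R)}.\qedhere
\]
\end{proof}

\section{Counting solutions of \texorpdfstring{$\tr(gh)=t$}{tr(gh)=t}}\label{sec:count}

In this section $K\subset\CC$ is a number field stable under complex conjugation, and implied constants depend only on its degree. We will prove the following two estimates.

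\begin{proposition}\label{prop:traces}
Let $\cS\subset\SL_2(K)$ be a set of size at most $B$, consisting of loxodromic elements of equal length. Then the elements of $\cS$ have at most $\Delta(B)^{O(1)}$ different traces.
\end{proposition}

\begin{proposition}\label{prop:bilinear}
Let $\Lambda\subset\SL_2(K)$ be a discrete subgroup of $\SL_2(\CC)$, and let $\cP,\cQ\subset\Lambda$ be finite sets whose union has size at most $B$. Then for every $t\in\CC\setminus[-2,2]$ we have
\[
	\#\{(g,h)\in\cP\times\cQ:\tr(gh)=t\}\le4\,\#\cQ+\Delta(B)^{O(1)}\,\#\cP\,(\#\cQ)^{1/2}.
\]
\end{proposition}

Both rest on the divisor bound in an extension of $K$. The extension varies, so we need a version that is uniform over fields of bounded degree. This is well known (compare \cite{Chang}), and we include the short proof.

\begin{lemma}\label{lem:divisor}
Let $E$ be a number field of degree $d$, let $D\in E^\times$, and let $\mathcal A\subset E$ have size at most $B$. Then the equation $xy=D$ has at most $\Delta(B)^{O_d(1)}$ solutions with $x,y\in\mathcal A$.
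\end{lemma}

\begin{proof}
After multiplying $x$ and $y$ by the denominator $q$, and $D$ by $q^2$, we may assume that $x$ and $y$ are algebraic integers whose conjugates are bounded by $B$. If there is a solution, then $n=|N_{E/\Q}(D)|$ is a positive integer with $n\le B^{2d}$, and the ideal $(x)$ divides $(n)$. A prime power $p^k$ has
\[
	\prod_{\mathfrak p\mid p}(ke_{\mathfrak p}+1)\le(k+1)^d
\]
ideal divisors in $E$, where $e_{\mathfrak p}$ is the ramification index. Hence there are at most $\tau(n)^d\le\Delta(B)^{O_d(1)}$ possibilities for $(x)$, by the classical bound for the divisor function $\tau$.

Since $|N_{E/\Q}(x)|\ge1$, every conjugate of $x$ has absolute value between $B^{1-d}$ and $B$. The vector formed by the logarithms of these absolute values therefore lies in one of $O_d((\log B)^d)$ unit cubes in $\R^d$. If $x$ and $x'$ generate the same ideal and belong to the same cube, then $x/x'$ is an algebraic integer of degree at most $d$ whose conjugates are bounded by $e$. There are only $O_d(1)$ such numbers. As $x$ determines $y$, this proves the lemma.
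\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:traces}]
Let $\gamma\in\cS$ have trace $t$ and eigenvalue $\lambda$, with $|\lambda|>1$. The number $\mu=\lambda\overline\lambda>1$ does not depend on $\gamma$, and it has degree at most $4$ over $K$. From $t=\lambda+1/\lambda$ and $\overline t=\mu/\lambda+\lambda/\mu$ we obtain
\[
	\lambda=\frac{\mu t-\overline t}{\mu-\mu^{-1}}\in K(\mu).
\]
Thus the eigenvalues of all elements of $\cS$ lie in the single field $K(\mu)$, and they form a set of size at most $B^{O(1)}$. Now apply Lemma~\ref{lem:divisor} to the equation $\lambda\cdot\lambda^{-1}=1$.
\end{proof}

The next lemma says that two trace conditions almost determine an element of a discrete group.

\begin{lemma}\label{lem:conic}
Let $\Lambda$ and $t$ be as in Proposition~\ref{prop:bilinear}. Let $w\in\Lambda$ satisfy $w\ne1$ and $\tr w\ne-2$, and let $\cS\subset\Lambda$ be such that $\cS\cup\{w\}$ has size at most $B$. Then
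\[
	\#\{\gamma\in\cS:\tr\gamma=\tr(w\gamma)=t\}\le\Delta(B)^{O(1)}.
\]
\end{lemma}

\begin{proof}
We use the fact that a loxodromic element $\gamma$ and a unipotent element $u\ne1$ of a discrete group have no common eigenvector. Indeed, if they had one, then $\gamma^nu\gamma^{-n}$ would tend to $1$ as $n\to+\infty$ or as $n\to-\infty$.

Suppose first that $\tr w=2$. In a suitable basis $w=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and $\tr(w\gamma)-\tr\gamma$ is the lower left entry of $\gamma$. A solution $\gamma$ would be loxodromic and upper triangular, so there is none.

Now suppose that $\tr w\ne\pm2$, so that $w$ has distinct eigenvalues $\nu$ and $\nu^{-1}$. Let $W$ be a matrix whose first column is a non-zero column of $w-\nu^{-1}$ and whose second column is a non-zero column of $w-\nu$. Then we may write
\[
	W^{-1}wW=\begin{pmatrix}\nu&0\\0&\nu^{-1}\end{pmatrix},\qquad
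	W^{-1}\gamma W=\begin{pmatrix}a&x\\y&b\end{pmatrix}.
\]
The trace conditions become $a+b=t$ and $\nu a+\nu^{-1}b=t$, which determine $a$ and $b$. Hence
\[
	xy=D,
\]
where $D=ab-1$ does not depend on $\gamma$.

If $D\ne0$, observe that $x\det W$ and $y\det W$ are entries of $\adj(W)\gamma W$, where $\adj$ denotes the adjugate. As $\gamma$ varies over $\cS$, they range over a subset of $K(\nu)$ of size at most $B^{O(1)}$. Their product is $D(\det W)^2$ and they determine $\gamma$, so Lemma~\ref{lem:divisor} gives the stated bound.

If $D=0$, we claim that $x=y=0$, which leaves at most one solution. Otherwise $W^{-1}\gamma W$ is triangular but not diagonal. Since $\nu^2\ne1$, the commutator $w\gamma w^{-1}\gamma^{-1}$ is then a unipotent element different from $1$ which shares an eigenvector with $\gamma$. This is impossible.
\end{proof}

The case $\tr w=-2$ has to be excluded from the lemma, since the conic is then a parabola and may contain many elements of $\Lambda$. We avoid it by a combinatorial argument.

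\begin{proof}[Proof of Proposition~\ref{prop:bilinear}]
Call an ordered pair $(g,g')$ of distinct elements of $\cP$ \emph{bad} if $\tr(g'g^{-1})=-2$, and \emph{good} otherwise. The expression $\tr(X\adj(Y))$ is a symmetric bilinear form on the four-dimensional space of $2\times2$ matrices, and it equals $\tr(XY^{-1})$ on $\SL_2(\CC)$. If five elements of $\cP$ were pairwise bad, their Gram matrix would have $2$ on the diagonal and $-2$ elsewhere. That matrix has eigenvalues $4,4,4,4,-6$, so it has rank five, which is impossible. By Tur\'an's theorem, any $k$ elements of $\cP$ therefore contain at most $\frac34k^2$ bad pairs, and so at least $\frac14k^2-k$ good pairs.

For $h\in\cQ$ let $k(h)$ be the number of $g\in\cP$ with $\tr(gh)=t$. The quantity to be bounded is $I=\sum_hk(h)$. Let $J$ be the number of triples $(g,g',h)\in\cP\times\cP\times\cQ$ such that $(g,g')$ is good and
\[
	\tr(gh)=\tr(g'h)=t.
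\]
Fixing $h$ first and using the Cauchy--Schwarz inequality, we find that
\[
	J\ge\sum_{h\in\cQ}\left(\tfrac14k(h)^2-k(h)\right)\ge\frac{I^2}{4\,\#\cQ}-I.
\]
Now fix the good pair $(g,g')$ first, and put $w=g'g^{-1}$ and $\gamma=gh$. The conditions on $h$ become $\tr\gamma=\tr(w\gamma)=t$, and the set $g\cQ\cup\{w\}$ has size at most $B^{O(1)}$. Lemma~\ref{lem:conic} yields
\[
	J\le(\#\cP)^2\Delta(B)^{O(1)}.
\]
The lower bound for $J$ implies that $I\le4\,\#\cQ+2(J\,\#\cQ)^{1/2}$, and inserting the upper bound completes the proof.
\end{proof}

\end{document}
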